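\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\supp}{\operatorname{supp}}
\DeclareMathOperator{\interior}{int}
\newcommand{\act}{\!\curvearrowright\!}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
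\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\bd}{\bar{\partial}}

\title{Simplicity of quasi-regular and covariant representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a discrete group $\G$ act minimally on a locally compact space $X$. For every subgroup $\La$ of a point stabilizer, we characterize simplicity of the $C^*$-algebra generated by the covariant representation on $\ell^2(\G/\La)$. When $X$ is a point, this covers all quasi-regular representations of $\G$. For uniformly recurrent subgroups the criterion is intrinsic, and it leads to a classification of the simple representations of this kind up to weak equivalence. For a full stabilizer, simplicity amounts to the existence of a certain invariant mean on $X$. Contrary to a statement of Kalantar and Scarparo, it does not force the group of germs to be amenable.
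\end{abstract}

\maketitle

\section{Introduction}

Simplicity of the reduced $C^*$-algebra of a discrete group $\G$ can be read off from the Furstenberg boundary (\cite{KK}, \cite{BKKO}) or from the amenable uniformly recurrent subgroups of $\G$ (\cite{Ken}). The aim of this paper is to find the corresponding criteria when $\ell^2(\G)$ is replaced by $\ell^2(\G/\La)$ for an arbitrary subgroup $\La$.

We work in the covariant setting of Kalantar and Scarparo \cite{KS21}. Let $X$ be a minimal locally compact $\G$-space, and let $\cS(X,\G)$ be the space of pairs $s=(x,\La)$, where $x\in X$ and $\La$ is a subgroup of the stabilizer $\G_x$. On $\ell^2(\G/\La)$ we have the quasi-regular representation $\la_{\G/\La}$ and the multiplication operators $\rho_x(f)\delta_{g\La}=f(gx)\delta_{g\La}$, for $f\in C_0(X)$. Together they define a representation $\pi_s$ of the full crossed product, with image
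\[
A_s:=C^*_{\la_{\G/\La}\times\rho_x}(\G,X)=\overline{\mathrm{span}}\{\rho_x(f)\la_{\G/\La}(g):f\in C_0(X),\ g\in\G\}.
\]
If $X$ is a point, then $A_s=C^*_{\la_{\G/\La}}(\G)$.

Earlier work concentrates on the two ends of the range $\{e\}\le\La\le\G_x$. For $\La=\{e\}$ one has $A_s=C_0(X)\rtimes_r\G$, whose simplicity was characterized in \cite{Kaw} and \cite[Theorem 6.3]{KS21}. For countable $\G$ and compact $X$, Bray and Kennedy \cite{BrK} recently gave a criterion in terms of stabilizers, following \cite{HK}; there are groupoid versions in \cite{KKLRU} and \cite{Bol}. Subgroups containing the open stabilizer $\G_x^0$ are the subject of \cite{KS20} and \cite{KS21}; see also \cite{Kaw}, \cite{Elek} and \cite{FG}. Other special classes of subgroups are treated in \cite{BekK}.

Our main result covers the whole range. To each $s$ we attach a locally compact $\G$-space $\partial_s$ with a proper equivariant map $\bb\colon\partial_s\to X$. Every $b\in\partial_s$ gives a new pair $s_b:=(\bb(b),\G_b)$. The symbol $\prec$ denotes weak containment.

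\begin{theorem*}[Theorem~\ref{thm:main}]
For every $s\in\cS(X,\G)$, the following are equivalent:
\begin{enumerate}
\item[(i)] $A_s$ is simple.
\item[(ii)] If $t\in\cS(X,\G)$ and $\pi_t\prec\pi_s$, then $\pi_s\prec\pi_t$.
\item[(iii)] The action $\G\act\partial_s$ is minimal, and $\pi_s\prec\pi_{s_b}$ for some $b\in\partial_s$.
\end{enumerate}
\end{theorem*}

When $X$ is a point, $\partial_s$ is the Furstenberg--Hamana boundary of $\la_{\G/\La}$, introduced by Bearden and Kalantar \cite{BeaK} and, in an equivalent form, by Monod \cite{Mon}. The idea of applying this boundary to simplicity questions appears in the work of Amini \cite{Am}. We point out that the $\G$-space $\partial_s$ alone does not decide whether $A_s$ is simple (Example~\ref{ex:S3}).

The usual boundary argument does not apply here, because the algebra of functions on the boundary need not be $\G$-injective. So there is no formal reason for a quotient of $A_s$ to admit a boundary map. The main step of the proof (Proposition~\ref{prop:key}) constructs such maps from vectors fixed by finite subsets of $\G_b$.

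A minimal closed invariant subset of $\cS(X,\G)$ will be called a \emph{URS over $X$}, and its elements \emph{uniformly recurrent}. For such pairs, representations can be removed from the criterion altogether.

\begin{theorem*}[Theorem~\ref{thm:urs}]
Let $\cH$ be a URS over $X$ and $s=(x,\La)\in\cH$. The following are equivalent:
\begin{enumerate}
\item[(i)] $A_s$ is simple.
\item[(ii)] $s_b\in\cH$ for every $b\in\partial_s$.
\item[(iii)] If $\La\le K\le\G_x$ and $K$ fixes a mean on $\G/\La$ concentrated at $x$, then $(x,\La)$ lies in the orbit closure of $(x,K)$.
\end{enumerate}
For countable $\G$, they are also equivalent to:
\begin{enumerate}
\item[(iv)] If $(z,H)\in\cH$, the pair $(z,K)$ is uniformly recurrent, and $H$ is a co-amenable subgroup of $K$, then $(z,K)\in\cH$.
\end{enumerate}
\end{theorem*}

For $\La=\{e\}$ these are the known criteria of \cite{KK}, \cite{Ken}, \cite{Kaw} and \cite{KS21}. We also show that every $A_s$ has a simple quotient of the form $A_t$, and that the representations $\pi_s$ with simple image are classified, up to weak equivalence, by the URSs over $X$ modulo mutual relative co-amenability (Corollary~\ref{cor:class}). An example illustrating the theorem answers a question left open in \cite{Bol}: one $C^*$-simple isotropy group does not suffice for simplicity of the reduced $C^*$-algebra of a minimal Hausdorff \'etale groupoid (Example~\ref{ex:odometer}).

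We then return to the case $\La=\G_x$. According to \cite[Theorem 5.6]{KS21}, for countable $\G$ the algebra $A_{(x,\G_x)}$ is simple exactly when the group of germs $\G_x/\G_x^0$ is amenable. Amenability is indeed sufficient, but it is not necessary. The correct statement, which needs no countability assumption, is as follows.

\begin{theorem*}[Theorem~\ref{thm:stab}]
The algebra $C^*_{\la_{\G/\G_x}\times\rho_x}(\G,X)$ is simple if and only if there is a $\G_x$-invariant mean on the set $X$ which gives mass $1$ to each neighborhood of $x$ and mass $0$ to each meager set.
\end{theorem*}

For general subgroups our criterion still involves one weak containment. The last result shows that this is inherent in the problem: any question about weak containment of a quasi-regular representation in a faithful permutation representation of a countable group is a question about simplicity.

\begin{theorem*}[Corollary~\ref{cor:univ}]
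Let a countable group $G$ act faithfully on a non-empty countable set $S$. There are a boundary action of a countable group $\G$ on the Cantor set $X$ and a point $x$ with $\G_x/\G_x^0\simeq G$ such that, for every $L\le G$ with preimage $\La\le\G_x$,
\[
A_{(x,\La)}\text{ is simple}\iff C^*_{\la_{\G/\La}}(\G)\text{ is simple}\iff\la_{G/L}\prec\la_S.
\]
\end{theorem*}

In particular, every countable group is the group of germs at a point $x$ for which $A_{(x,\G_x)}$ is simple.

Section 2 fixes notation and relates weak containment to invariant means. The boundary $\partial_s$ is constructed in Section 3, and the main theorem is proved in Section 4. Section 5 deals with uniformly recurrent subgroups, and Section 6 with stabilizers.

\section{Preliminaries}

\subsection{Spaces of subgroups}
We fix a discrete group $\G$, not necessarily countable, and a minimal action of $\G$ on a non-empty locally compact Hausdorff space $X$. The fixed set of $g\in\G$ in a $\G$-set $Y$ is written $Y^g$, and $\G_x^0:=\{g\in\G:x\in\interior X^g\}$.

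Give the set $\Sub(\G)\subset\{0,1\}^\G$ of subgroups the product topology. Then $\cS(X,\G)$ is closed in $X\times\Sub(\G)$, it is invariant under $g(x,\La):=(gx,g\La g^{-1})$, and its projection to $X$ is proper. We write $(x,\La)\le(z,K)$ if $x=z$ and $\La\le K$. This is a closed relation. A URS over a point is a uniformly recurrent subgroup in the sense of Glasner and Weiss \cite{GW}.

Suppose that a locally compact $\G$-space $Y$ has a proper equivariant map to $X$. As proper maps are closed, each non-empty closed invariant subset of $Y$ maps onto $X$, and so meets any given (compact) fiber. By Zorn's lemma, it contains a minimal non-empty closed invariant subset. We use this without further mention.

\subsection{Covariant representations}
For representations of $C_0(X)\rtimes\G$, the relation $\sigma\prec\pi$ means $\ker\pi\subset\ker\sigma$. We refer to \cite{BO} for Arveson's extension theorem and for multiplicative domains of unital completely positive (ucp) maps.

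Let $s=(x,\La)$ and $t=(z,H)$. The representation $\pi_t$ is the GNS representation of the state $fu_g\mapsto f(z)\one_H(g)$. This state depends continuously on $t$, and $\pi_{gs}$ is unitarily equivalent to $\pi_s$. Hence
\begin{equation}\label{eq:closure}
t\in\overline{\G s}\implies\pi_t\prec\pi_s.
\end{equation}
Extending states and using multiplicative domains, we also see that $\pi_t\prec\pi_s$ if and only if some state $\varphi$ on $B(\ell^2(\G/\La))$ satisfies
\begin{equation}\label{eq:state}
\varphi(\rho_x(f))=f(z),\qquad\varphi(\la_{\G/\La}(g))=\one_H(g)\qquad(f\in C_0(X),\ g\in\G).
\end{equation}

\begin{definition}
An \emph{$X$-algebra} is a unital $\G$-$C^*$-algebra $M$ with an equivariant $*$-homomorphism $\iota_M\colon C_0(X)\to M$. An \emph{$X$-map} is an equivariant ucp map $\psi\colon M\to M'$ between $X$-algebras with $\psi\iota_M=\iota_{M'}$. For $t=(z,H)\in\cS(X,\G)$, a \emph{$t$-state} on $M$ is an $H$-invariant state $\varphi$ with $\varphi\iota_M=\delta_z$.
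\end{definition}

If $(v,\varrho)$ is a covariant representation on a Hilbert space $\cV$, then $B(\cV)$ is an $X$-algebra. For $s=(x,\La)$, we write $\ell^\infty_s$ for the $X$-algebra $(\ell^\infty(\G/\La),\rho_x)$. A $t$-state $\varphi$ on $M$ gives an $X$-map
\[
P_\varphi\colon M\to\ell^\infty_t,\qquad P_\varphi(a)(gH):=\varphi(g^{-1}a).
\]
Conversely, an $X$-map $M\to\ell^\infty_t$ followed by evaluation at the coset $H$ is a $t$-state.

\begin{lemma}\label{lem:arv}
Let $t=(z,H)$, and let $(v,\varrho)$ be a nondegenerate covariant representation on $\cV$ which is weakly contained in $\pi_t$. Then there is an $X$-map $\theta\colon B(\ell^2(\G/H))\to B(\cV)$ such that $\theta(\la_{\G/H}(g))=v(g)$ for all $g\in\G$. Its multiplicative domain contains $\la_{\G/H}(\G)$ and $A_t$.
\end{lemma}
\begin{proof}
The representation of $A_t$ on $\cV$ extends to the multiplier algebra $M(A_t)\subset B(\ell^2(\G/H))$, and the extension sends $\la_{\G/H}(g)$ to $v(g)$. Extend it further by Arveson's theorem. The resulting ucp map has $M(A_t)$ in its multiplicative domain, so it is equivariant.
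\end{proof}

\subsection{Invariant means}
A \emph{mean} on a set $\Omega$ is a state on $\ell^\infty(\Omega)$, or equivalently a finitely additive probability measure on all subsets of $\Omega$. A subgroup $H\le K$ is \emph{co-amenable} if there is a $K$-invariant mean on $K/H$. We need the following form of Day's convexity argument.

\begin{lemma}\label{lem:day}
Let a group $H$ act on a set $\Omega$, and let $\cF$ be a non-empty family of subsets of $\Omega$, closed under finite intersections. There is an $H$-invariant mean $m$ with $m(E)=1$ for all $E\in\cF$ if and only if, for every $E\in\cF$, finite $F\subset H$ and $\eps>0$, there is a finitely supported probability measure $\mu$ on $E$ with
\[
\sum_{h\in F}\|h\mu-\mu\|_1<\eps.
\]
In this case $\mu$ can be chosen with support in a single $\langle F\rangle$-orbit.
\end{lemma}
\begin{proof}
If $m(E)=1$, then $m$ is a weak* limit of finitely supported probability measures $\mu$ on $E$. If $m$ is invariant, then $0$ lies in the weak closure, hence in the norm closure, of the convex set of tuples $(h\mu-\mu)_{h\in F}\in\ell^1(\Omega)^F$. For the converse, take a weak* cluster point. Finally, the displayed sum is a convex combination of the corresponding sums for the normalized restrictions of $\mu$ to the $\langle F\rangle$-orbits.
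\end{proof}

Let $\nu$ be a finitely supported probability measure on $\G$, and let $\nu_H$ be its image on $\G/H$. For finite $F\subset\G$, put
\[
d_F(\nu,H):=\sum_{h\in F}\|h\nu_H-\nu_H\|_1.
\]
As a function of $H$, this depends only on $H\cap T^{-1}T$, where $T:=(F\cup\{e\})\supp\nu$. In particular it is locally constant. Moreover, $d_F(\nu k,H)=d_F(\nu,kHk^{-1})$, where $\nu k$ is the right translate of $\nu$ by $k\in\G$.

Given $s=(x,\La)$, a mean $m$ on $\G/\La$ is \emph{concentrated at} $z\in X$ if $m\rho_x=\delta_z$. Equivalently, $m(\{g\La:gx\in V\})=1$ for each neighborhood $V$ of $z$.

\begin{definition}
For $s=(x,\La)$ and $t=(z,H)$, we write $t\lesssim s$ if $H$ fixes a mean on $\G/\La$ concentrated at $z$. We write $s\approx t$ if $s\lesssim t\lesssim s$.
\end{definition}

When $X$ is a point, this is the relative co-amenability of Caprace and Monod \cite{CM}. We have $t\lesssim s$ if and only if there is an $X$-map $\ell^\infty_s\to\ell^\infty_t$, so $\lesssim$ is transitive. If $s=(x,\La)\le t=(x,K)$, then $s\lesssim t$, and if moreover $\La$ is co-amenable in $K$, then $s\approx t$. Also, $(z,H)\lesssim(x,\{e\})$ if and only if $H$ is amenable. Indeed, $H$ acts freely on $\G$, and the means concentrated at $z$ form a non-empty compact convex $H$-invariant set.

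\begin{lemma}\label{lem:means}
Let $s=(x,\La)$ and $t=(z,H)$.
\begin{enumerate}
\item[(i)] If $\pi_t\prec\pi_s$, then $t\lesssim s$.
\item[(ii)] Let $m$ be an $H$-invariant mean on $\G/\La$ concentrated at $z$. Suppose that for each $g\notin H$ there is $E_g\subset\G/\La$ with $m(E_g)=1$ and $gE_g\cap E_g=\emptyset$. Then $\pi_t\prec\pi_s$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i). A state as in \eqref{eq:state} has $\la_{\G/\La}(H)$ in its multiplicative domain. So it is $H$-invariant, and restricts to a $t$-state on $\ell^\infty_s$.

(ii). By Lemma~\ref{lem:day}, there is a net $(\mu_i)$ of probability measures with $\|h\mu_i-\mu_i\|_1\to0$ for $h\in H$, which is eventually supported in each $E_g$ and in each set $\{k\La:kx\in V\}$, for $V$ a neighborhood of $z$. The unit vectors $\xi_i:=\sqrt{\mu_i}$ satisfy $\|\la_{\G/\La}(h)\xi_i-\xi_i\|^2\le\|h\mu_i-\mu_i\|_1$. For $g\notin H$, eventually $\la_{\G/\La}(g)\xi_i\perp\xi_i$. Thus any cluster point of the associated vector states satisfies \eqref{eq:state}.
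\end{proof}

\section{Boundaries of subgroups of stabilizers}

The next construction is a relative form of those in \cite{Ham} and \cite{BeaK}. For the argument with compact convex semigroups, compare \cite{Mar}.

\begin{proposition}\label{prop:bd}
For every $s\in\cS(X,\G)$ there is a commutative $X$-algebra $C(\bd_s)$ such that:
\begin{enumerate}
\item[(i)] there exist $X$-maps $P\colon C(\bd_s)\to\ell^\infty_s$ and $\Phi\colon\ell^\infty_s\to C(\bd_s)$;
\item[(ii)] the only $X$-map $C(\bd_s)\to C(\bd_s)$ is the identity.
\end{enumerate}
It is unique up to isomorphism and depends only on the $\approx$-class of $s$. The compact space $\bd_s$ is extremally disconnected.
\end{proposition}
\begin{proof}
The semigroup $\cM$ of $X$-maps $\ell^\infty_s\to\ell^\infty_s$ is convex and compact in the point-weak* topology, and each map $\theta\mapsto\theta\psi$ is continuous and affine. Choose a minimal closed left ideal $L\subset\cM$, and let $\psi\in L$. Then $L=\cM\psi$ is convex. By the Markov--Kakutani theorem, $\{\theta\in L:\theta\psi=\theta\}$ is non-empty. Being a closed left ideal, it equals $L$. Fixing $\Phi\in L$, we conclude that
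\[
\Phi\psi\Phi=\Phi\qquad\text{for all }\psi\in\cM.
\]
In particular $\Phi$ is idempotent. By the Choi--Effros theorem \cite{CE}, its range is an injective $C^*$-algebra under the product $(a,a')\mapsto\Phi(aa')$. This is a commutative $X$-algebra $C(\bd_s)$, and $\bd_s$ is extremally disconnected by injectivity. Let $P$ be the inclusion. If $\alpha$ is an $X$-map of $C(\bd_s)$ to itself, then the displayed identity with $\psi=\alpha\Phi$ gives $\alpha\Phi=\Phi$. This proves (ii).

Between two algebras satisfying (i) and (ii) there are $X$-maps in both directions. They are mutually inverse ucp maps, hence $*$-isomorphisms. Finally, (i) depends only on the $\approx$-class of $s$.
\end{proof}

By (ii), $\Phi P=\mathrm{id}$ for \emph{any} two maps as in (i). Write $\iota\colon C_0(X)\to C(\bd_s)$ for the structure map.

\begin{definition}
The \emph{boundary} of $s$ is the open invariant set
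\[
\partial_s:=\{b\in\bd_s:\delta_b\iota\ne0\}.
\]
The map $\bb\colon\partial_s\to X$ is given by $\delta_b\iota=\delta_{\bb(b)}$, and $s_b:=(\bb(b),\G_b)$ for $b\in\partial_s$.
\end{definition}

The map $\bb$ is continuous, equivariant and proper. The set $\partial_s$ is dense in $\bd_s$. Indeed, its closure is clopen, and the characteristic function $q$ of this closure satisfies $P(q)\ge\rho_x(f)$ whenever $0\le f\le1$. Hence $P(q)=1$ and $q=\Phi P(q)=1$.

By Frol\'ik's theorem \cite{Fro}, a homeomorphism of an extremally disconnected compact space has a clopen fixed set. Therefore the equivariant map $b\mapsto s_b$ is continuous, and it is proper because $\bb$ is.

For $s=(x,\{e\})$ the algebra $\ell^\infty_s$ is $\G$-injective, and $\partial_s$ is the space $\partial(\G,X)$ of \cite{KS21}.

\begin{proposition}\label{prop:points}
Let $s=(x,\La)$ and $b\in\partial_s$.
\begin{enumerate}
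\item[(i)] $\pi_{s_b}\prec\pi_s$.
\item[(ii)] There is $t\in\overline{\G s}$ with $t\le s_b$.
\item[(iii)] If some $X$-map $\Phi\colon\ell^\infty_s\to C(\bd_s)$ satisfies $\Phi(\one_{(\G/\La)^g})(b)=1$ for all $g\in\G_b$, then $s_b\in\overline{\G s}$.
\item[(iv)] If $s\lesssim s_b$, then the orbit of $b$ is dense in $\bd_s$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $P$ and $\Phi$ as in Proposition~\ref{prop:bd}; for (iii), use the given $\Phi$. The mean $m:=\delta_b\Phi$ is $\G_b$-invariant and concentrated at $z:=\bb(b)$. For $g\notin\G_b$, choose a clopen neighborhood $U$ of $b$ with $gU\cap U=\emptyset$, and set
\[
E_g:=\{P(\one_U)>1/2\}\subset\G/\La.
\]
Since $P(\one_U)+P(\one_{gU})\le1$, we have $gE_g\cap E_g=\emptyset$. Since $1-\one_{E_g}\le2(1-P(\one_U))$ and $m(P(\one_U))=\one_U(b)=1$, we have $m(E_g)=1$. Now (i) follows from Lemma~\ref{lem:means}.

The sets $E_g$ and the sets $\{k\La:kx\in V\}$, for $V$ a neighborhood of $z$, all have mass $1$. So there is a net $(k_i\La)$ which eventually lies in each of them. Then $k_ix\to z$, and each $g\notin\G_b$ is eventually outside $k_i\La k_i^{-1}$. A cluster point $t$ of $(k_is)$ therefore satisfies $t\le s_b$, which proves (ii). In the situation of (iii), we can also require the net to lie eventually in $(\G/\La)^g$ for each $g\in\G_b$. Then $t=s_b$.

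For (iv), compose the restriction $C(\bd_s)\to\ell^\infty(\G b)=\ell^\infty_{s_b}$ with an $X$-map $\ell^\infty_{s_b}\to\ell^\infty_s$ and with $\Phi$. The result is the identity, so the restriction is injective.
\end{proof}

\section{Boundary maps and simplicity}

Fix $s=(x,\La)\in\cS(X,\G)$. By a \emph{boundary map} we mean an $X$-map with values in $C(\bd_s)$.

Suppose that $b\in\partial_s$ has dense orbit. Regard $C(\bd_s)$ as an algebra of multiplication operators on $\ell^2(\G b)$, write $\la_b:=\la_{\G/\G_b}$, and put
\[
D_b:=\overline{\mathrm{span}}\{f\la_b(g):f\in C(\bd_s),\ g\in\G\}.
\]
This is an $X$-algebra containing $A_{s_b}$. The following uniqueness statement is modeled on \cite[Theorem 4.8]{KS21}.

\begin{lemma}\label{lem:uniq}
If $b\in\partial_s$ has dense orbit, then $D_b$ has exactly one boundary map $\E$. It is faithful, and $\E(f\la_b(g))=f\one_{\bd_s^g}$ for $f\in C(\bd_s)$ and $g\in\G$.
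\end{lemma}
\begin{proof}
The diagonal expectation $B(\ell^2(\G b))\to\ell^\infty(\G b)$ is a faithful $X$-map, and on $D_b$ it is given by the stated formula.

Let $\psi$ be any boundary map on $D_b$. It is the identity on $C(\bd_s)$, and so it is a $C(\bd_s)$-bimodule map. From $\la_b(g)\one_{\bd_s^g}=\one_{\bd_s^g}$ we get $\psi(\la_b(g))=1$ on $\bd_s^g$. Any other point has a clopen neighborhood $U$ with $gU\cap U=\emptyset$. Then $\one_U\la_b(g)\one_U=0$, so $\psi(\la_b(g))$ vanishes on $U$.
\end{proof}

We now come to the existence of boundary maps on quotients.

\begin{proposition}\label{prop:key}
Suppose that $\partial_s$ is minimal, and let $b\in\partial_s$ satisfy $s\lesssim s_b$. Then $A_{s_b}$ is simple.
\end{proposition}
\begin{proof}
Let $\sigma$ be a nondegenerate representation of $A_{s_b}$ on a Hilbert space $\cV\ne0$, given by a covariant pair $(v,\varrho)$. We must show that $\sigma$ is injective. Let $\theta\colon B(\ell^2(\G b))\to B(\cV)$ be the extension of $\sigma$ from Lemma~\ref{lem:arv}.

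We claim that $\theta(\one_U)\ne0$ for each non-empty compact open $U\subset\partial_s$. Choose $h\in C_c(X)$ with $0\le h\le1$ and $\varrho(h)\ne0$. By minimality, finitely many translates $g_jU$ cover the compact set $\bb^{-1}(\supp h)$. Hence
\[
\varrho(h)=\theta(\iota(h))\le\sum_jv(g_j)\theta(\one_U)v(g_j)^*,
\]
and the claim follows.

For each compact open neighborhood $U\subset\partial_s$ of $b$, pick a unit vector $\xi_U$ in the range of $\theta(\one_U)$. Let $g\in\G_b$. For small $U$ we have $U\subset\bd_s^g$, so that
\[
v(g)\theta(\one_U)=\theta(\la_b(g)\one_U)=\theta(\one_U),
\]
and thus $v(g)\xi_U=\xi_U$. In the same way, if $f\in C_0(X)$ is constant near $z:=\bb(b)$, then $\varrho(f)\xi_U=f(z)\xi_U$ for small $U$. Such functions are dense in $C_0(X)$. Therefore any cluster point $\varphi$ of the vector states of the $\xi_U$, as $U$ shrinks to $b$, is an $s_b$-state on $B(\cV)$.

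Since $s\lesssim s_b$, we obtain a chain of $X$-maps
\[
D_b\xrightarrow{\ \theta\ }B(\cV)\xrightarrow{\ P_\varphi\ }\ell^\infty_{s_b}\longrightarrow\ell^\infty_s\xrightarrow{\ \Phi\ }C(\bd_s).
\]
By Lemma~\ref{lem:uniq}, their composition is the faithful map $\E$. If $a\in\ker\sigma$, then $\theta(a^*a)=0$. Hence $\E(a^*a)=0$ and $a=0$.
\end{proof}

\begin{theorem}\label{thm:main}
For every $s\in\cS(X,\G)$, the following are equivalent:
\begin{enumerate}
\item[(i)] $A_s$ is simple.
\item[(ii)] If $t\in\cS(X,\G)$ and $\pi_t\prec\pi_s$, then $\pi_s\prec\pi_t$.
\item[(iii)] The action $\G\act\partial_s$ is minimal, and $\pi_s\prec\pi_{s_b}$ for some $b\in\partial_s$.
\end{enumerate}
In this case $\pi_s$ is weakly equivalent to $\pi_{s_b}$ for every $b\in\partial_s$.
\end{theorem}
\begin{proof}
(i)$\implies$(ii) holds because $A_t$ is a non-zero quotient of $A_s$.

(ii)$\implies$(iii). Let $b\in\partial_s$ be arbitrary. By Proposition~\ref{prop:points}(i) and the assumption, $\pi_s$ and $\pi_{s_b}$ are weakly equivalent. Lemma~\ref{lem:means} gives $s\lesssim s_b$, so $b$ has dense orbit by Proposition~\ref{prop:points}(iv).

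(iii)$\implies$(i). Again $s\lesssim s_b$, so $A_{s_b}$ is simple by Proposition~\ref{prop:key}. The algebra $A_s$ is a non-zero quotient of it.
\end{proof}

When $X$ is a point and $\La=\{e\}$, the equivalence of (i) and (ii) is \cite[Theorem 3.8]{BKKO}. Simplicity also has the following dynamical consequence.

\begin{proposition}\label{prop:nec}
Suppose that $A_s$ is simple. If $s\le t\lesssim s$, then $s_b\in\overline{\G t}$ for every $b\in\partial_s$. In particular, $s_b\in\overline{\G s}$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:main}, $b$ has dense orbit and $\pi_s\prec\pi_{s_b}$. Let $\theta\colon B(\ell^2(\G b))\to B(\ell^2(\G/\La))$ be given by Lemma~\ref{lem:arv}. Composing $\theta|_{D_b}$ with the diagonal expectation and with $\Phi\colon\ell^\infty_s\to C(\bd_s)$, we get a boundary map, which must be $\E$. Evaluating at $\la_b(g)$ yields
\[
\Phi(\one_{(\G/\La)^g})=\one_{\bd_s^g}\qquad(g\in\G).
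\]
Write $t=(x,K)$. As $t\approx s$, we have $\bd_t=\bd_s$. The pullback $j\colon\ell^\infty_t\to\ell^\infty_s$ is an $X$-map with $j(\one_{(\G/K)^g})\ge\one_{(\G/\La)^g}$. So Proposition~\ref{prop:points}(iii) applies to $t$ and $\Phi j$.
\end{proof}

\section{Simplicity for uniformly recurrent subgroups}

Let $\cH$ be a URS over $X$. By \eqref{eq:closure} and Lemma~\ref{lem:means}, the elements of $\cH$ give weakly equivalent representations and lie in a single $\approx$-class. We may therefore write $\pi_\cH$, $A_\cH$ and $\partial_\cH$, and speak of $\approx$-classes of URSs. Put
\[
\widehat\cH:=\{s_b:b\in\partial_\cH\}.
\]
For the trivial URS over a point, this is the Furstenberg URS of \cite{LBMB}.

\begin{proposition}\label{prop:hat}
Let $\cH$ be a URS over $X$. Then $\partial_\cH$ is minimal, $\widehat\cH$ is a URS with $\widehat\cH\approx\cH$, and $A_{\widehat\cH}$ is simple.
\end{proposition}
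\begin{proof}
Let $b\in\partial_\cH$. Proposition~\ref{prop:points} gives $t\in\cH$ with $t\le s_b$ and $\pi_{s_b}\prec\pi_t$. Hence $t\approx s_b$, and $b$ has dense orbit by part (iv) of that proposition. So $\partial_\cH$ is minimal, and its image under the proper map $b\mapsto s_b$ is a URS. Simplicity follows from Proposition~\ref{prop:key}.
\end{proof}

\begin{theorem}\label{thm:urs}
Let $\cH$ be a URS over $X$ and $s=(x,\La)\in\cH$. The following are equivalent:
\begin{enumerate}
\item[(i)] $A_s$ is simple.
\item[(ii)] $\widehat\cH=\cH$.
\item[(iii)] If $s\le t\lesssim s$, then $s\in\overline{\G t}$.
\end{enumerate}
For countable $\G$, they are also equivalent to:
\begin{enumerate}
\item[(iv)] If $(z,H)\in\cH$, the pair $(z,K)$ is uniformly recurrent, and $H$ is a co-amenable subgroup of $K$, then $(z,K)\in\cH$.
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition~\ref{prop:hat} gives (ii)$\implies$(i). Assume (i), and let $b\in\partial_s$. By Proposition~\ref{prop:nec}, $s_b\in\cH$, which proves (ii). If $t$ is as in (iii), the same proposition gives $s\in\overline{\G s_b}\subset\overline{\G t}$, which proves (iii).

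For the remaining implications, consider
\[
R:=\{(t,b)\in\cH\times\partial_\cH:t\le s_b\}.
\]
This set is closed and invariant, and it is non-empty by Proposition~\ref{prop:points}(ii). It lies in the fiber product of $\cH$ and $\partial_\cH$ over $X$, so its projections to $\cH$, $\partial_\cH$ and $X$ are proper.

(iii)$\implies$(ii). Since $\cH$ is minimal, $R$ projects onto $\cH$. Choose $b$ with $s\le s_b$. We also have $s_b\lesssim s$, so $s\in\overline{\G s_b}=\widehat\cH$.

(i)$\implies$(iv). Condition (i) does not depend on $s\in\cH$, so (iii) holds at $(z,H)$. Thus the URS $\overline{\G(z,K)}$ meets $\cH$, and hence equals $\cH$.

(iv)$\implies$(ii), for countable $\G$. Let $Y\subset R$ be a minimal closed invariant set. For finite $F\subset\G$ and $\eps>0$, let $O(F,\eps)$ be the set of $((z,H),b)\in Y$ such that
\[
d_{F\cap\G_b}(\nu,H)<\eps
\]
for some finitely supported probability measure $\nu$ on $\G_b$. These sets are open, since $b\mapsto\G_b$ is continuous. They decrease as $F$ grows and $\eps$ shrinks, and $gO(F,\eps)=O(gFg^{-1},\eps)$.

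Fix $(t,b)\in Y$, with $t=(z,H)$, and a compact open neighborhood $C\subset\partial_\cH$ of $b$. We claim that each $O(F,\eps)$ meets the compact set $Y\cap(\cH\times C)$. Put $F_0:=F\cap\G_b$, and choose a compact open neighborhood $U\subset C$ of $b$ such that $F\cap\G_{b'}=F_0$ for all $b'\in U$. The formula $P(f)(gH):=f(gb)$ defines an $X$-map $P\colon C(\bd_t)\to\ell^\infty_t$. Let $\Phi\colon\ell^\infty_t\to C(\bd_t)$ be any $X$-map. Since $\Phi P=\mathrm{id}$, the $\G_b$-invariant mean $\delta_b\Phi$ gives mass $1$ to $\{gH:gb\in U\}$. By Lemma~\ref{lem:day}, including its last assertion, there are $k\in\G$ with $kb\in U$ and a finitely supported probability measure $\nu$ on $\langle F_0\rangle$ such that
\[
d_{F_0}(\nu,kHk^{-1})=d_{F_0}(\nu k,H)<\eps.
\]
As $F\cap\G_{kb}=F_0$, we get $(kt,kb)\in O(F,\eps)$. This proves the claim.

By compactness, the closed invariant set $\bigcap_{F,\eps}\overline{O(F,\eps)}$ is non-empty, so it equals $Y$. Thus each $O(F,\eps)$ is dense. By Baire's theorem, some $((z',H'),b')$ belongs to all of the countably many sets $O(F,1/n)$. Then $H'$ is co-amenable in $\G_{b'}$ by Lemma~\ref{lem:day}. Now (iv) gives $s_{b'}\in\cH$, and so $\widehat\cH=\cH$.
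\end{proof}

\begin{corollary}\label{cor:class}
\begin{enumerate}
\item[(i)] Each $\approx$-class of URSs over $X$ contains exactly one URS whose $C^*$-algebra is simple.
\item[(ii)] Let $s\in\cS(X,\G)$ and let $\cH\subset\overline{\G s}$ be a URS. Then $A_{\widehat\cH}$ is a simple quotient of $A_s$. The algebra $A_s$ is simple if and only if $\widehat\cH=\cH$ and $\pi_s\prec\pi_\cH$.
\item[(iii)] The map $\cH\mapsto\pi_{\widehat\cH}$ induces a bijection from the $\approx$-classes of URSs over $X$ onto the weak equivalence classes of the representations $\pi_s$ for which $A_s$ is simple.
\end{enumerate}
\end{corollary}
\begin{proof}
The URS $\widehat\cH$ depends only on the class of $\cH$, so (i) follows from Proposition~\ref{prop:hat} and Theorem~\ref{thm:urs}. For (ii), use in addition that $\pi_{\widehat\cH}\prec\pi_\cH\prec\pi_s$. The map in (iii) is surjective by (ii), and injective by Lemma~\ref{lem:means}(i).
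\end{proof}

Koopman representations give no further simple $C^*$-algebras.

\begin{corollary}
Let $\kappa$ be the Koopman representation of a nonsingular action of $\G$ on a non-zero $\sigma$-finite measure space $(Y,\eta)$. Then $\kappa$ weakly contains a quasi-regular representation which generates a simple $C^*$-algebra. In particular, if $C^*_\kappa(\G)$ is simple, then $\kappa$ is weakly equivalent to one of the representations in Corollary~\ref{cor:class}(iii), with $X$ a point.
\end{corollary}
\begin{proof}
Take $X$ to be a point. The construction in Proposition~\ref{prop:bd} applies unchanged to the commutative von Neumann algebra $L^\infty(Y,\eta)$. Let $b$ be a point of the resulting space. As in Proposition~\ref{prop:points}, we get a $\G_b$-invariant state $m$ on $L^\infty(Y,\eta)$ and, for $g\notin\G_b$, sets $E_g$ with $m(E_g)=1$ and $\eta(gE_g\cap E_g)=0$. Day's argument in $L^1(Y,\eta)$ gives a net of asymptotically $\G_b$-invariant probability densities $\mu_i$, eventually supported in each $E_g$. Then $\langle\kappa(g)\sqrt{\mu_i},\sqrt{\mu_i}\rangle\to\one_{\G_b}(g)$, so $\la_{\G/\G_b}\prec\kappa$. Now apply Corollary~\ref{cor:class}(ii) to $\G_b$.
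\end{proof}

The next example shows that in Theorem~\ref{thm:urs}(iv) it is not enough to test one element of $\cH$.

\begin{example}\label{ex:odometer}
Let $\G=\langle a\rangle*\langle\tau\rangle=(\Z/2\Z)*\Z$, let $a_n:=\tau^na\tau^{-n}$, and let $N:=\langle a_n:n\in\Z\rangle$, which is the free product of the groups $\langle a_n\rangle$. Let $\G$ act on the $2$-adic integers $X$ by $ax=x$ and $\tau x=x+1$. All stabilizers equal $N$.

Define finite groups $Q_k$, each with an ordered list of $2^k$ generators, as follows. Put $Q_0:=\Z/2\Z$. Using residual finiteness, let $Q_{k+1}$ be a finite quotient of $Q_k*Q_k$ such that the quotient map is injective on the set of products of at most $k+1$ elements of the factors. Its list of generators is the concatenation of the two lists.

A \emph{$k$-block} of $x\in X$ is an interval $I=[n,n+2^k)\subset\Z$ with $n\equiv x\bmod2^k$. Let $R_I$ be the kernel of the map $\langle a_j:j\in I\rangle\to Q_k$ which matches the generators in order. Let $H_x$ be the normal closure in $N$ of the groups $R_I$, for all blocks $I$ of $x$. Then $H_{x+1}=\tau H_x\tau^{-1}$.

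If $x\notin\Z$, then $\Z$ is an increasing union of blocks. So $N/H_x$ is an increasing union of copies of the $Q_k$, and is infinite and locally finite. If $x\in\Z$, the same is true of each of the half-lines $(-\infty,x)$ and $[x,\infty)$, and no block meets both. So $N/H_x$ is a free product of two infinite locally finite groups, and is $C^*$-simple by \cite{PS}.

The map $x\mapsto H_x$ is continuous. To see this, fix $w\in N$. If $x\notin\Z$, then all letters of $w$ are indexed by some $k$-block $I$ of $x$, and for $x'\equiv x\bmod2^k$ we have $w\in H_{x'}$ if and only if $w\in R_I$. If $x\in\Z$, choose $k$ such that $w$ is a word of length at most $k$ in the $a_j$ with $j\in[x-2^k,x+2^k)$. Suppose that $x'-x$ has finite $2$-adic valuation $l\ge k$. Then $[x-2^l,x+2^l)$ is an $(l+1)$-block of $x'$. Hence $w\in H_{x'}$ if and only if $w$ is trivial in $Q_{l+1}$, if and only if it is trivial in $Q_l*Q_l$, if and only if $w\in H_x$.

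Thus $\cH:=\{(x,H_x):x\in X\}$ is a URS over $X$. For $x\notin\Z$, the group $H_x$ is proper and co-amenable in $N$, so $A_\cH$ is not simple by Theorem~\ref{thm:urs}. On the other hand, if $H_0\le K\le N$ and $K/H_0$ is amenable, then $H_0$ is a limit of $N$-conjugates of $K$ by Kennedy's theorem \cite{Ken}. So the condition in Theorem~\ref{thm:urs}(iv) holds at $(0,H_0)$.

Finally, the quotient of $\G\ltimes X$ by the clopen normal subgroup bundle $(H_x)_{x\in X}$ is a second countable minimal Hausdorff \'etale groupoid with compact unit space. Its regular representations are the $\pi_{(x,H_x)}$, so its reduced $C^*$-algebra is $A_\cH$. This algebra is not simple, although the isotropy group $N/H_0$ is $C^*$-simple. Whether this can happen was left open in \cite[Section 1]{Bol}.
\end{example}

\section{Simplicity for stabilizers}

Consider the closed invariant set
\[
\cG:=\{(z,H)\in\cS(X,\G):\G_z^0\le H\}.
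\]
For countable $F\subset\G$, the set $M_F:=\bigcup_{g\in F}(X^g\setminus\interior X^g)$ is meager, and
\begin{equation}\label{eq:generic}
H\cap F=\G_z\cap F\qquad\text{whenever }(z,H)\in\cG\text{ and }z\notin M_F.
\end{equation}
Fix a compact set $C\subset X$ with non-empty interior. For each meager $M\subset X$, choose $y_M\in C\setminus M$. Direct the meager sets by inclusion, let $t_0\in\cG$ be a cluster point of the net $(y_M,\G_{y_M})$, and put $\cZ:=\overline{\G t_0}$.

The set $\cZ$ is a version of the stabilizer URS of \cite{GW}. For countable $\G$, simplicity of $A_\cZ$ is contained in \cite[Section 5]{KS21}.

\begin{proposition}\label{prop:germ}
The set $\cZ$ is the only URS contained in $\cG$, and it contains $(z,\G_z)$ whenever $\G_z=\G_z^0$. For $s\in\cG$, the algebra $A_s$ is simple if and only if $\pi_s\prec\pi_\cZ$.
\end{proposition}
\begin{proof}
Let $s\in\cG$. Since $\overline{\G s}$ projects onto $X$, we can choose $(y_M,H_M)\in\overline{\G s}$ for each $M$. By \eqref{eq:generic}, $t_0$ is also a cluster point of this net. So $t_0\in\overline{\G s}$ for all $s\in\cG$, and $\cZ$ is the only URS in $\cG$. If $\G_z=\G_z^0$, then $(z,\G_z)$ is the only point of $\cG$ over $z$, so it lies in $\cZ$.

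Proposition~\ref{prop:points}(ii) gives $\widehat\cZ\subset\cG$, whence $\widehat\cZ=\cZ$. The last assertion now follows from Corollary~\ref{cor:class}(ii).
\end{proof}

\begin{theorem}\label{thm:stab}
For $x\in X$, the following are equivalent:
\begin{enumerate}
\item[(i)] $C^*_{\la_{\G/\G_x}\times\rho_x}(\G,X)$ is simple.
\item[(ii)] $(x,\G_x)\lesssim t$ for some, equivalently every, $t\in\cZ$.
\item[(iii)] There is a $\G_x$-invariant mean on the set $X$ which gives mass $1$ to each neighborhood of $x$ and mass $0$ to each meager set.
\end{enumerate}
\end{theorem}
\begin{proof}
(i)$\iff$(ii). Write $t_0=(z,H)$. Every $g\notin\G_x$ satisfies $gV\cap V=\emptyset$ for some neighborhood $V$ of $x$. The set $\{kH:kz\in V\}$ is then disjoint from its $g$-translate, and has mass $1$ for each mean concentrated at $x$. By Lemma~\ref{lem:means}, $(x,\G_x)\lesssim t_0$ if and only if $\pi_{(x,\G_x)}\prec\pi_{t_0}$. Now use Proposition~\ref{prop:germ}.

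For the other two implications we verify the condition in Lemma~\ref{lem:day}. Fix a finite set $F\subset\G_x$, a number $\eps>0$ and an open neighborhood $V$ of $x$. For a finitely supported probability measure $\nu$ on $\G$, consider the open set
\[
W_\nu:=\{(y,K)\in\cS(X,\G):d_F(\nu,K)<\eps,\ (\supp\nu)y\subset V\}.
\]

(ii)$\implies$(iii). By Lemma~\ref{lem:day}, $t_0\in W_\nu$ for some $\nu$. Let $M\subset X$ be meager. By the choice of $t_0$, there is $y\notin(\supp\nu)^{-1}M$ with $(y,\G_y)\in W_\nu$. The image $\mu$ of $\nu$ under $g\mapsto gy$ is supported in $V\setminus M$ and satisfies $\sum_{h\in F}\|h\mu-\mu\|_1<\eps$. So Lemma~\ref{lem:day} applies to the family of all sets $V\setminus M$.

(iii)$\implies$(ii). The group $\G_0:=\langle F\rangle$ is countable. Apply Lemma~\ref{lem:day} to $V\setminus M_{\G_0}$, taking the measure in a single $\G_0$-orbit. We obtain $y\notin M_{\G_0}$ and a measure $\nu$ on $\G_0$ with $(y,\G_y)\in W_\nu$. Choose $(y,K)\in\cZ$. By \eqref{eq:generic}, $K\cap\G_0=\G_y\cap\G_0$, so $(y,K)\in W_\nu$. Hence $kt_0\in W_\nu$ for some $k\in\G$, that is, $t_0\in W_{\nu k}$. As $F$, $\eps$ and $V$ were arbitrary, $(x,\G_x)\lesssim t_0$.
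\end{proof}

\begin{remark}
The means on $X$ which give mass $1$ to neighborhoods of $x$ and vanish on meager sets form a compact convex $\G_x$-invariant set. It is non-empty by Baire's theorem, and $\G_x^0$ fixes it pointwise. So (iii) holds if $\G_x/\G_x^0$ is amenable. This recovers the sufficiency part of \cite[Theorem 5.6]{KS21}, now for all discrete groups.
\end{remark}

\subsection*{A family of boundary actions}

The following construction prescribes the action of the group of germs near a point. It is inspired by the groupoids of Higson, Lafforgue and Skandalis \cite{HLS}. Related constructions appear in \cite{Hu25} and \cite{Bol}, and the influence of nearby orbits on the representations of an isotropy group is the theme of \cite{CN}.

Let a countable group $G$ act on a countably infinite set $\Sigma$, so that each $g\ne e$ moves infinitely many points. Let $X$ be the set of finite and infinite words over $\Sigma$, and let $x$ be the empty word. Give $X$ the topology generated by the sets $uX$, for finite words $u$, and their complements. Then $X$ is a Cantor set, and the sets
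\[
V_E:=X\setminus\bigcup_{a\in E}aX\qquad(E\subset\Sigma\text{ finite})
\]
form a neighborhood basis at $x$. Let $G$ act on $X$ through the first letter: $gx=x$ and $g(aw)=(ga)w$ for $a\in\Sigma$ and $w\in X$.

For finite words $u,u'$ and $g\in G$, we have a homeomorphism
\[
uX\to u'X,\qquad uw\mapsto u'(gw).
\]
Inverses and non-empty compositions of such maps are of the same form. Let $\G$ be the group of homeomorphisms of $X$ which agree near each point with one of these maps. It contains $G$, and it is countable by compactness of $X$. Each $\gamma\in\G_x$ agrees near $x$ with a unique $q(\gamma)\in G$. The homomorphism $q\colon\G_x\to G$ has kernel $\G_x^0$ and is the identity on $G$.

For a non-empty finite word $u$, let $\sigma_u\in\G$ exchange $w$ and $uw$ for all $w\notin uX$, and fix $uuX$ pointwise. Then $X=uX\cup\sigma_u(uX)$. Every non-empty open set contains such a set $uX$, so the action is minimal. Given a probability measure $\eta$ on $X$, take an infinite word $y$ which is not an atom of $\eta$, with prefixes $u_n$. Then $\eta(u_nX)\to0$, and so $\sigma_{u_n}\eta\to\delta_y$. Thus the action is also strongly proximal; that is, $X$ is a $\G$-boundary.

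Near an infinite word, each element of $\G$ has the form $uw\mapsto u'w$. If $u\ne u'$, this map has at most one fixed point, and that point is eventually periodic. Fix an infinite word $z$ which is not eventually periodic. Then $\G_z=\G_z^0$, so $(z,\G_z)\in\cZ$.

For distinct $a,a'\in\Sigma$, let $\tau_{a,a'}\in\G_x^0$ exchange $aw$ and $a'w$ for all $w$, and fix all other words. The orbit $\G z$ consists of infinite words and is invariant under these maps. Splitting off the first letter, we can therefore write $\G z=\Sigma\times\Omega$ for some set $\Omega$. On $\ell^2(\G z)=\ell^2(\Sigma)\otimes\ell^2(\Omega)$ we have
\[
\la_{\G/\G_z}(g)=\la_\Sigma(g)\otimes1\quad(g\in G),\qquad\rho_z(\one_{aX})=p_a\otimes1\quad(a\in\Sigma),
\]
where $\la_\Sigma$ is the permutation representation and $p_a$ is the projection onto $\mathbb{C}\delta_a$.

\begin{theorem}\label{thm:univ}
Let $L\le G$ and $\La:=q^{-1}(L)$. The following are equivalent:
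\begin{enumerate}
\item[(i)] $A_{(x,\La)}$ is simple.
\item[(ii)] $C^*_{\la_{\G/\La}}(\G)$ is simple.
\item[(iii)] There is a state $\varphi_0$ on $B(\ell^2(\Sigma))$ which vanishes on the compact operators and satisfies $\varphi_0(\la_\Sigma(g))=\one_L(g)$ for all $g\in G$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i)$\implies$(ii). We use an argument from \cite[Section 7]{BKKO}. Let $J$ be a proper ideal of $C^*_{\la_{\G/\La}}(\G)$. The states of $A_{(x,\La)}$ vanishing on $J$ form a non-empty compact $\G$-invariant set. By strong proximality, one of them restricts to a point evaluation on $C(X)$. This state vanishes on $\rho_x(f)J\rho_x(f')$ for all $f,f'\in C(X)$, and hence on the ideal of $A_{(x,\La)}$ generated by $J$. So $J=0$.

(ii)$\implies$(iii). By Proposition~\ref{prop:germ} and \eqref{eq:closure}, $\la_{\G/\G_z}\prec\la_{\G/\La}$. By simplicity, the two are weakly equivalent. So there is a state $\varphi$ on $B(\ell^2(\G z))$ with $\varphi\la_{\G/\G_z}=\one_\La$. It is $\La$-invariant. Since $\tau_{a,a'}\in\La$, it takes the same value on the infinitely many orthogonal projections $p_a\otimes1$, and this value must be $0$. Put $\varphi_0(T):=\varphi(T\otimes1)$.

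(iii)$\implies$(i). Extend $T\otimes1\mapsto\varphi_0(T)$ to a state $\varphi$ on $B(\ell^2(\G z))$. Then $\varphi(\rho_z(\one_{V_E}))=1$ for all finite $E\subset\Sigma$. Hence $\varphi\rho_z=\delta_x$, and $\varphi$ is unchanged by compression with $\rho_z(\one_{V_E})$. For large $E$, the compression of $\la_{\G/\G_z}(\gamma)$ is zero if $\gamma\notin\G_x$, and equals that of $\la_{\G/\G_z}(q(\gamma))$ if $\gamma\in\G_x$. Therefore $\varphi\la_{\G/\G_z}=\one_\La$. By \eqref{eq:state}, $\pi_{(x,\La)}\prec\pi_{(z,\G_z)}$, and Proposition~\ref{prop:germ} applies.
\end{proof}

\begin{corollary}\label{cor:univ}
Let $G$ act faithfully on a non-empty countable set $S$, and take $\Sigma:=S\times\N$. Then the conditions of Theorem~\ref{thm:univ} hold if and only if $\la_{G/L}\prec\la_S$.
\end{corollary}
\begin{proof}
The representation $\la_\Sigma$ is an infinite multiple of $\la_S$. So the $C^*$-algebra it generates is isomorphic to $C^*_{\la_S}(G)$ and embeds in the Calkin algebra. Thus (iii) says exactly that $\one_L$ defines a state on $C^*_{\la_S}(G)$.
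\end{proof}

For recent progress on this weak containment problem in the case $L=\{e\}$, see \cite{Hu26}.

\begin{example}\label{ex:counter}
Let $G$ be any countable group, $S:=G\sqcup\{*\}$ and $L:=G$. The fixed point $*$ gives $\la_{G/L}\prec\la_S$. So both $C^*_{\la_{\G/\G_x}\times\rho_x}(\G,X)$ and $C^*_{\la_{\G/\G_x}}(\G)$ are simple, while $\G_x/\G_x^0\simeq G$.

For non-amenable $G$, this contradicts the necessity part of \cite[Theorem 5.6]{KS21} and of its analogue in \cite[Section 5]{KS20}, as stated in the arXiv versions. The gap is in \cite[Proposition 2.2]{KS21}, where co-amenability of $\La_1$ in $\La_2$ is deduced from $\la_{\G/\La_2}\prec\la_{\G/\La_1}$. In our example $\pi_{(x,\G_x)}\prec\pi_\cZ\prec\pi_{(x,\G_x^0)}$, but $\G_x^0$ is not co-amenable in $\G_x$.
\end{example}

\begin{example}
Amenability is not necessary even when the groupoid of germs is Hausdorff, that is, when $\interior X^\gamma$ is closed for every $\gamma\in\G$. Let $G$ be free of rank two, let $(G_n)$ be a decreasing sequence of normal subgroups of finite index with trivial intersection, and let $\Sigma:=\bigsqcup_nG/G_n$. The normalized characteristic functions of the sets $G/G_n$ are $G$-invariant and tend weakly to $0$. So Theorem~\ref{thm:univ}(iii) holds with $L=G$.

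Each $g\ne e$ fixes only finitely many letters, so $x$ is an isolated point of $X^g$. All finite words lie in the orbit of $x$. Together with the local form of $\G$ near infinite words, this shows that each fixed point of an element $\gamma\in\G$ is either an interior point or an isolated point of $X^\gamma$. Hence $\interior X^\gamma$ is closed.
\end{example}

\begin{example}\label{ex:S3}
Let $G$ be the symmetric group of $S=\{1,2,3\}$. Then $\la_S$ contains the trivial representation but not the sign. So the algebras in Theorem~\ref{thm:univ} are simple for $\La=\G_x$ and not simple for $\La=\G_x^0$. Since $\G_x^0$ has finite index in $\G_x$, the two subgroups have the same boundary, both over $X$ and over a point. This boundary is minimal by Theorem~\ref{thm:main}. Thus the weak containment in Theorem~\ref{thm:main}(iii) cannot be replaced by any property of the $\G$-space $\partial_s$ alone.
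\end{example}

\end{document}
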